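# Real symmetric Gelfand pairs and the regularity conjecture of Aizenbud and Gourevitch

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which real reductive symmetric pairs have multiplicity one. They are exactly the pairs for which $G$-conjugate regular semisimple elements of $\mathfrak p$ are $H$-conjugate. The main step is a proof of the Aizenbud–Gourevitch regularity conjecture over $\mathbb R$. We also disprove that conjecture over every $p$-adic field. With the recent solution over $\mathbb C$, this decides the conjecture over every local field of characteristic zero.

## 1. Introduction

Let $\mathbf G$ be a reductive group over a local field $F$ of characteristic zero, with an involution $\theta$. Put $G=\mathbf G(F)$, $H=G^\theta$ and $\sigma(g)=\theta(g)^{-1}$. Let $\mathfrak g=\mathfrak h\oplus\mathfrak p$ be the eigenspace decomposition. Following [AG1], the pair $(G,H)$ is called:

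- **Gelfand** if $m(\pi):=\dim\operatorname{Hom}_H(\pi,\mathbb C)\le1$ for every irreducible admissible $\pi$ (Casselman–Wallach, if $F$ is Archimedean);
- **GK** if every tempered bi-$H$-invariant distribution on $G$ is $\sigma$-invariant;
- **good** if $\sigma$ preserves every closed double coset $HgH$.

An element $g\in G$ is *admissible* if conjugation by $g$ commutes with $\theta$, its square acts on $\mathfrak p$ as an element of $H$, and it preserves every closed $H$-orbit in $\mathfrak p$. The pair is **regular** if the following holds for every admissible $g$: if $g$ fixes all $H$-invariant tempered distributions on the complement of the nilpotent cone in $\mathfrak p/\mathfrak p^{\mathbf H}$, then it fixes all those on $\mathfrak p/\mathfrak p^{\mathbf H}$.

Aizenbud and Gourevitch conjectured that every symmetric pair is regular, and hence that every good pair is GK [AG1, Conjectures 4 and 3]. The obstacle is invariant distributions supported on singular orbits. In the Archimedean case these carry transversal derivatives, and they are the subject of [AG3].

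**Previous results.** Regularity over every $F$ is known for several classical families [AG1, AG2] and for Sekiguchi's nice pairs [Ai]. See also [AS]. Over $\mathbb C$, after a reduction by Rubio [Ru], the conjecture was proved in 2026 by Li, Xiao and Yu [LXY] and, for connected groups, by Ge [Ge]. This gave van Dijk's conjecture on complex symmetric pairs. Over $\mathbb R$ many symmetric pairs are not Gelfand. Carmeli [Ca] found a necessary condition and classified the Gelfand pairs in several classical families.

We prove the following.

**Theorem A.** *Let $F=\mathbb R$ and let $\mathbf G$ be connected. The following are equivalent.*

1. *$(G,H)$ is a Gelfand pair.*
2. *$m(\pi^\infty)\le 1$ for every irreducible unitary $\pi$.*
3. *Regular semisimple elements of $\mathfrak p$ that are $G$-conjugate are $H$-conjugate.*
4. *$(G,H)$ is good.*
5. *$(G,H)$ is GK.*

**Theorem B.** *Every real symmetric pair is regular. In fact, every admissible element fixes every $H$-invariant distribution on $\mathfrak p$.*

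**Theorem C.** *Over every $p$-adic field, some form of $(\mathrm{Spin}_5,\mathrm{Spin}_4)$ is good but is neither regular, nor GK, nor Gelfand.*

Theorems A and B rest on a statement about Lie algebras. Let $\mathfrak g$ be real semisimple and put $\hat H=\operatorname{Aut}(\mathfrak g)^\theta$. Let $H_0\subset\hat H$ be the image of $\mathbf G_{sc}^\theta(\mathbb R)$, where $\mathbf G_{sc}$ is the simply connected algebraic group. The group $\Pi=\hat H/H_0$ is finite.

**Theorem D.** *Every irreducible representation of $\Pi$ that occurs in the space $C^{-\infty}(\mathfrak p)^{H_0}$ of invariant generalized functions occurs in the permutation representation on the closed $H_0$-orbits.*

For classical pairs we use the Gaussian test functions of [LXY, Ge]. Over $\mathbb R$ these lead to a twisted commuting scheme and to new sign characters, which we control by a normal form for Pfaffians. For exceptional pairs we restrict to a Slodowy slice, as in [AG3], and use a parity constraint and the real Chevalley involution. For complex simple factors we quote the preprint [LXY], in the form stated at the end of §2.

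## 2. Reductions for Theorem D

We use the basic facts of [KR, RS]. An $H_0$-orbit in $\mathfrak p$ is closed exactly when it is semisimple. Distinct closed orbits have disjoint invariant neighbourhoods. The closure of an orbit contains the semisimple parts of its elements. The nilpotent cone $\mathcal N$ has finitely many orbits.

Let $\Pi_v$ be the image in $\Pi$ of the stabilizer $\hat H_v$. Call an irreducible representation of a subgroup $\Sigma\subset\Pi$ *visible* if it has a nonzero $(\Sigma\cap\Pi_v)$-fixed vector for some semisimple $v$. This means that it occurs in the permutation representation on closed orbits. By restriction, Theorem D for $\Pi$ implies the same statement for every $\Sigma$.

Let $\Pi'\subset\Pi$ be the subgroup fixing all $\mathfrak h$-invariant polynomials on $\mathfrak p$.

**Lemma 2.1.** *Let $\Pi'\subset\Sigma\subset\Pi$. An irreducible representation $\rho$ of $\Pi$ is visible if some constituent of $\rho|_\Sigma$ is visible.*

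*Proof.* Since closed orbits are separated, $\Pi_{v'}\subset\Pi_v$ for all semisimple $v'$ near a semisimple $v$. For generic $v'$ we also have $\Pi_{v'}\subset\Pi'$. ∎

Suppose Theorem D is false, and take a counterexample with $\dim\mathfrak g$ minimal. Let $\rho$ be an invisible representation whose isotypic space $\mathcal E\subset C^{-\infty}(\mathfrak p)^{H_0}$ is nonzero.

The pair is indecomposable. To see this, write $\mathfrak g$ as the sum of the largest ideal contained in $\mathfrak h$ and of indecomposable pairs. The group $\Pi'$ fixes the Killing forms of the latter on $\mathfrak p$, so $\Pi'\subset\prod\Pi_i$. If $\boxtimes\rho_i$ occurs in $\mathcal E$, then pairing with product test functions shows that each $\rho_i$ occurs for its own factor. If there were several factors, minimality and Lemma 2.1 would make $\rho$ visible.

The next three lemmas adapt the descent and homogeneity methods of [Se, LS, AG1, Ai].

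**Lemma 2.2.** *Every element of $\mathcal E$ is supported in $\mathcal N$.*

*Proof.* It suffices to prove vanishing near each semisimple $v\ne0$. Put $\mathfrak g'=[\mathfrak g_v,\mathfrak g_v]$ and write $\mathfrak p_v=\mathfrak z\oplus\mathfrak p'$, with $\mathfrak z$ central in $\mathfrak g_v$. Let $N\subset\hat H$ be the pointwise stabilizer of $\mathfrak z$. The derived group of a Levi subgroup of $\mathbf G_{sc}$ is simply connected. Hence the image of $N\cap H_0$ in $\operatorname{Aut}(\mathfrak g')$ contains the group $H_0'$ attached to $\mathfrak g'$.

The space $\mathfrak p_v$ is transversal to the orbits wherever $d(w)=\det(\operatorname{ad}w\,|\,\mathfrak g/\mathfrak g_v)$ is nonzero. Restrict to that locus, multiply by a cutoff function of $d$, and pair with a test function on $\mathfrak z$. If $\mathcal E$ does not vanish near $v$, this gives a nonzero $N$-map $\mathcal E\to C^{-\infty}(\mathfrak p')^{H_0'}$. By minimality, $\rho$ has a nonzero $N_w$-fixed vector for some semisimple $w\in\mathfrak p'$.

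For generic $v'\in\mathfrak z+\mathbb Rw$, every operator in $\operatorname{ad}(\mathfrak z+\mathbb Rw)$ is a polynomial in $\operatorname{ad}v'$. Thus $\hat H_{v'}=N_w$, and $\rho$ is visible. This is a contradiction. ∎

Let $q$ be the Killing form on $\mathfrak p$, let $\Box$ be its Laplacian, and put $n=\dim\mathfrak p$.

**Lemma 2.3.** *The space $\mathcal E$ consists of tempered distributions and is stable under Fourier transform. It contains a nonzero $\xi$ that is homogeneous of degree $l-n/2$ for an integer $l\ge0$. If $q$ is split, then $\xi(-v)=(-1)^l\xi(v)$.*

*Proof.* Let $I$ be the ideal generated by the invariants without constant term. An element of $\mathcal E$ is killed by some $I^k$ near $0$, and hence everywhere, by invariance. The system $\mathfrak h\xi=I^k\xi=0$ is holonomic, so its solution germs at $0$ form a finite-dimensional space [Ka]. A global solution is determined by its germ. So dilations act locally finitely on $\mathcal E$, which implies temperedness.

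Fourier transform commutes with $\hat H$, so it preserves $\mathcal E$. Hence $q/2$ and $-\Box/2$ both act locally nilpotently. They generate $\mathfrak{sl}_2$, with neutral element the Euler operator plus $n/2$. Take for $\xi$ a highest weight vector, of weight $l$.

On the module generated by $\xi$, the operator $(q-\Box)/2$ is diagonalizable with eigenvalues congruent to $l$ modulo $2$. If $q$ is split, this operator is a difference of two harmonic oscillators. It acts by $b-a$ on Hermite functions of bidegree $(a,b)$, and these have parity $(-1)^{a+b}$. ∎

Fix this $\xi$. Choose $e\in\operatorname{supp}\xi$ whose orbit has maximal dimension, and a real $\mathfrak{sl}_2$-triple $(e,h,f)$ with $h\in\mathfrak h$ and $f\in\mathfrak p$. The maps $v\mapsto t\operatorname{Ad}(t^{-h/2})v$ act on the slice $S=e+\mathfrak p^f$ with *degrees* $d_i=1+m_i/2$, where the $m_i$ are the eigenvalues of $h$ on $\mathfrak p^e$. Put
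$$\Lambda=n/2-\textstyle\sum_i d_i .$$

**Lemma 2.4.** *The element $e$ is distinguished, that is, $\mathfrak p^e\subset\mathcal N$. Moreover $\xi|_S=D\delta_e$, where $0\neq D\in\operatorname{Sym}(\mathfrak p^f_{\mathbb C})=\mathbb C[\mathfrak p^e]$ has weighted degree $\Lambda-l$. In particular $\Lambda\ge0$.*

*Proof.* The other nilpotent points of $S$ lie in larger orbits, so $\xi|_S$ is supported at $e$. It is nonzero by transversality, and its degree follows from homogeneity.

The top-order part $D_0$ of $D$ is the transversal symbol of $\xi$ on the conormal space $\mathfrak p^e$. Let $P$ be a homogeneous invariant of positive degree. By Fourier transform, $P(\partial)^k\xi=0$ for some $k$. Taking symbols gives $P^kD_0=0$ on $\mathfrak p^e$. So $P$ vanishes there. ∎

We now use two known results.

**Nice pairs** [Se, LS, Ai]. One has $\Lambda<0$ for every distinguished $e$ if the complexified pair is a sum of group pairs $(\mathfrak s\oplus\mathfrak s,\mathfrak s)$, or has one of the following types: AI, CI, AIII with equal blocks, BDI with block sizes differing by at most two, EI, EII, EV, EVIII, FI, G. Lemma 2.4 excludes these pairs.

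**Complex pairs** [LXY, §1.1; condition (F) of §2]. Let $\mathfrak g$ be complex simple and $\theta$ complex linear. Suppose an $\mathfrak h$-invariant tempered distribution and its Fourier transform are both supported in $\mathcal N$. Then it is fixed by every complex automorphism of the pair that fixes all invariant polynomials. Elements of $\Pi'$ are complex linear, since they fix the complex Killing form. So $\rho|_{\Pi'}$ would be trivial, contrary to Lemma 2.1.

Thus $\mathfrak g$ is absolutely simple and the pair is not nice.

## 3. Classical pairs

The remaining classical types are AII, CII, DIII, and AIII and BDI with unequal blocks. We treat $(\mathfrak{sl}_4,\mathfrak{sp}_4)$ and all pairs in $\mathfrak{so}_8$ as BDI. Triality then plays no role.

### 3.1. The Gaussian argument

Choose a Cartan involution $\tau$ commuting with $\theta$. The compact group $U=\hat H^\tau$ surjects onto $\Pi$. Write $v\in\mathfrak p$ as $x+y$ with $\tau x=x$ and $\tau y=-y$. Define
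$$\mathcal R=\mathbb C[\mathfrak p]/(\text{coordinates of }[x,y]),\qquad \mathcal Z=\{v\in\mathfrak p:[x,y]=0\}.$$
The ring $\mathcal R$ need not be reduced.

**Lemma 3.1.** *The $U$-type $\rho^*$ occurs in $\mathcal R$, and all its vectors vanish on $\mathcal Z$.*

*Proof.* Let $B$ be the Killing form and put $\phi(v)=e^{B(v,\tau v)}$. For $X\in\mathfrak h$ with $\tau X=-X$, differentiation along $[X,v]$ gives
$$X(P\phi)=\big(XP-4B(X,[x,y])P\big)\phi,\qquad \deg XP\le\deg P.$$
The quadrics $B(X,[x,y])$ generate the ideal defining $\mathcal R$. Let $\mathcal H\cong\mathcal R$ be a graded $U$-stable complement to this ideal. By induction on degree, an invariant tempered distribution that kills $\mathcal H\phi$ kills $\mathbb C[\mathfrak p]\phi$, which is dense in Schwartz space. So $\mathcal E$ embeds in $\mathcal H^*$.

A point $v\in\mathcal Z$ is semisimple, with elliptic part $x$ and hyperbolic part $y$. Hence $\hat H_v$ is $\tau$-stable, and $U_v$ surjects onto $\Pi_v$. Evaluation at $v$ on a copy of $\rho^*$ is therefore a $\Pi_v$-fixed vector of $\rho$. It must be zero. ∎

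We show that no such $U$-type exists.

### 3.2. Traces

Let $V$ be the standard representation of $\mathfrak g_{\mathbb C}$. Let $s,t,u\in GL(V)$ have square $1$ and induce $\theta,\tau,\theta\tau$, whenever these automorphisms are conjugations. Then:

- $s$ anticommutes with $x$ and $y$;
- $t$ commutes with $x$ and anticommutes with $y$;
- $u$ anticommutes with $x$ and commutes with $y$.

In types B, C, D the space $V$ has a bilinear form, with adjoint $*$. In type A, if $\theta$ or else $\tau$ is outer, write it as $X\mapsto -X^*$ for a form on $V$. Let $U_1\subset GL(V)$ be the group that preserves the form, if there is one, and commutes with those of $s,t,u$ that are defined. It is a product of classical groups, and its Lie algebra maps onto $\mathfrak h^\tau_{\mathbb C}$.

**Lemma 3.2.** *The type $\rho^*$ does not occur in $\mathcal R^{U_1}$.*

*Proof.* By the first fundamental theorem [We, Pr], $\mathcal R^{U_1}$ is generated by traces of words in $x,y,s,t,u$. In $\mathcal R$ the matrices $x$ and $y$ commute. By cyclicity of the trace, the only nonconstant generators are
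$$\operatorname{tr}(x^ay^b),\qquad P_a=\operatorname{tr}(tx^a),\qquad Q_b=\operatorname{tr}(uy^b).$$

In type AII, outer automorphisms negate the cubic invariant. By Lemma 2.1 we may replace $U$ by its subgroup of inner automorphisms and $\rho$ by a constituent. In type AIII, conjugation by $s$ shows that all nonzero generators have even degree.

In all cases, therefore, $U$ fixes $\operatorname{tr}(x^ay^b)$. It multiplies the $P_a$ by one sign character $\alpha$ and the $Q_b$ by another, $\beta$. These record its action on $t$ and on $u$. A nonzero polynomial in $x$ alone, or in $y$ alone, is nonzero on $\mathcal Z$. So the only case left is that $\rho=\alpha\beta\notin\{1,\alpha,\beta\}$ and some $P_aQ_b\ne0$ in $\mathcal R$.

This excludes AII, where only one of $t,u$ exists. It also excludes AIII and BDI, where $U$ fixes $s$ and so $\alpha=\beta$. In the other types it forces $s,t,u$ to be traceless. Write $st=\epsilon ts$. Conjugating by $s$ and taking adjoints in $P_a$ and $Q_b$ gives $t^*=\epsilon t$ and $u^*=\epsilon u$. Hence $s^*=\epsilon s$. The pair is therefore
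$$(\mathfrak{sp}(2k,2k),\ \mathfrak{sp}(k,k)^2)\qquad\text{or}\qquad(\mathfrak{so}^*(4k),\ \mathfrak{gl}_k(\mathbb H)).$$

Each contains $k$ commuting copies of its model for $k=1$. On that model $P_2,Q_2$ are nonzero in the first case, and $P_1,Q_1$ in the second. If $k\ge2$, put $x$ in one copy and $y$ in another. This gives a point of $\mathcal Z$ where a function of type $\alpha\beta$ is nonzero, contrary to Lemma 3.1.

If $k=1$, only the first algebra is simple. The four joint eigenspaces of $s,t$ are symplectic planes, so the self-adjoint operator $x^2$ is scalar on each. By cyclicity, this scalar $\lambda_\pm$ depends only on the eigenvalue $\pm1$ of $t$. From $[x^2,y]=0$ we get $(\lambda_+-\lambda_-)y=0$. Since $P_{2m}=4(\lambda_+^m-\lambda_-^m)$ and the odd $P_a$ vanish, every $P_aQ_b$ is zero. ∎

### 3.3. Pfaffians

By Lemma 3.2, $U_1$ is disconnected, so it has orthogonal factors. Among our types this happens in three families.

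**(a)** $(\mathfrak{sl}_{p+r}(\mathbb R),\mathfrak s(\mathfrak{gl}_p\oplus\mathfrak{gl}_r))$ with $p\ne r$. Here $U_1=O(p)\times O(r)$, $x^*=-x$ and $y^*=y$.

**(b)** $(\mathfrak{so}(k,k),\mathfrak{gl}_k(\mathbb R))$. Here $U_1=O(k)$. We replace $V$ by $\mathbb C^k$ and regard $x,y$ as skew $k\times k$ matrices. The relation becomes $xy+yx=0$.

**(c)** $(\mathfrak{so}(p+p',r+r'),\mathfrak{so}(p,r)\oplus\mathfrak{so}(p',r'))$ with $p+r\ne p'+r'$. Here $x,y$ are skew, and $U_1$ is the product of the orthogonal groups of the four joint eigenspaces of $s,t$. Call two of these spaces *opposite* if $s$ has the same sign on them. Opposite spaces are joined by $xy$, and the other pairs by $x$ or by $y$.

In each case write $V=\bigoplus V_i$ and $U_1=\prod O(V_i)$, with projections $e_i$. Then $\rho|_{U_1}$ contains the determinant $\det_J$ of $V_J=\bigoplus_{i\in J}V_i$, for a nonempty set $J$ of nonzero summands.

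Let $A$ be the graded algebra with involution generated by the $e_i$ in degree $0$ and by $x,y$ in degree $1$, subject to the commutation rules above. It acts on $V\otimes\mathcal R$. Put $e_J=\sum_{i\in J}e_i$ and $A_J=e_JAe_J$.

The $\det_J$-semi-invariants in $\mathcal R$ are spanned over $\mathcal R^{U_1}$ by the Pfaffians $\operatorname{Pf}(a|V_J)$ of skew elements $a\in A_J$. Indeed, by the first fundamental theorem for $SO$ [We], a multilinear semi-invariant is a sum of contractions with one volume form of $V_J$. Each chain of contractions either closes up to a trace or joins two slots of the volume form.

**Lemma 3.3.** *Unless $J$ is an opposite pair in (c), it suffices to use homogeneous components of $\operatorname{Pf}(a)$ for those $a$ that have only terms of odd degree.*

*Proof.* The skew elements of even degree are spanned by the skew parts of $z\,e_ixy\,e_j$, with $z\in\mathbb C[x^2,y^2]$. We claim that for generic skew $a_1\in A_J$ of degree one, the map
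$$b\longmapsto ba_1+a_1b^*$$
sends the elements of degree $d-1$ onto the skew elements of any given even degree $d$. Surjectivity is an open condition, so one choice of $a_1$ suffices.

In (a) and (b), take $a_1=x$ and $b=ze_iy$. In (c), only opposite $i,j\in J$ contribute, and then $J$ contains a third index $k$. Take $a_1=e_J(x+y)e_J$ and $b=ze_i(x+y)e_k$. Then $ba_1$ is $ze_ixye_j$ plus a self-adjoint element. This proves the claim.

Now work modulo degrees above an arbitrary bound. The Pfaffians of generic skew $a$ span the same space as all Pfaffians. By the claim, successive substitutions $a\mapsto(1+b)a(1+b)^*$ remove the even terms of a generic $a$. Each substitution multiplies the Pfaffian by $\det(1+b)$, a unit of the truncated ring $\mathcal R^{U_1}$. ∎

**Case (a).** The group $H_0$ contains the image of $S(O(p)\times O(r))$, so $V_J=V$. An odd $a$ exchanges two spaces of different dimensions, so $\operatorname{Pf}(a)=0$. Thus $\rho^*$ does not occur in $\mathcal R$.

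**Case (b).** The group $U$ is generated by $O(k)$ and the central elements $\theta,\tau$. The integer $k$ must be even. All traces have even degree, so Lemma 3.3 gives $\rho(\theta)=(-1)^{k/2}$. This leaves two characters, distinguished by their value at $\tau$. They are the characters of the components of $\operatorname{Pf}(x+y)$ of bidegrees $(k/2,0)$ and $(k/2-1,1)$. Both components are nonzero on $\mathcal Z$, as one sees by placing $x$ and $y$ in complementary $2\times2$ blocks.

**Case (c).** Elements of $U$ outside $U_1$, if there are any, exchange opposite spaces.

Suppose first that $J$ is not an opposite pair. By Lemma 3.3, the two eigenspaces of $s$ in $V_J$ have equal dimension. Match real orthonormal bases of these eigenspaces, adapted to the $V_i$. On each resulting plane put an infinitesimal rotation or boost, according to its signature. This gives a point of $\mathcal Z$ where $\operatorname{Pf}(e_J(x+y)e_J)\ne0$.

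The $U$-span of this Pfaffian is $\rho^*$. This is clear if $U\subset U_1$. Otherwise $J$ is not $U$-stable, because $V_J\neq V$, and both representations are induced from $\det_J$. This contradicts Lemma 3.1.

Suppose next that $J=\{i,j\}$ is an opposite pair. Every skew element of $A_J$ is the skew part of some $ze_ixye_j$. So $\dim V_i=\dim V_j=:k$, and the semi-invariants are generated over $\mathcal R^{U_1}$ by the $U$-eigenvector
$$\Delta=\det(xy:V_j\to V_i).$$
The map $xy$ intertwines the even powers of $x$ and of $y$. Multiplying by its adjugate and taking traces shows that $\Delta$ kills the difference of their traces on $V_i$ and $V_j$. Up to sign, $P_a$ and $Q_b$ are twice these differences. Hence $\Delta P_a=\Delta Q_b=0$, and $\rho^*$ is the character of $\Delta$.

Since $xy=yx$ factors through each of the other two spaces, $\Delta\ne0$ forces both to have dimension at least $k$. Then $V$ contains $k$ copies of $\mathbb R^2\otimes\mathbb R^{1,1}$, each using one line from every summand. Let $x$ act by a rotation of the first factor and $y$ by a boost of the second. This is a point of $\mathcal Z$ with $\Delta\neq0$, again contradicting Lemma 3.1.

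So the counterexample is not classical.

## 4. Exceptional pairs

For FII and EIX we have $\operatorname{Aut}(\mathfrak g)=\mathbf G_{sc}(\mathbb R)$, so $\Pi=1$.

In type $E_6$, an element of $\hat H$ that is inner over $\mathbb C$ has three lifts to $\mathbf G_{sc}(\mathbb C)$. One of them is fixed by the $2$-group generated by $\theta$ and complex conjugation. So $|\Pi|\le2$, and the nontrivial class consists of outer automorphisms. For EIV this class contains $\theta$, which negates the cubic invariant. Hence $\Pi'=1$, and Lemma 2.1 applies.

It remains to treat EIII, EVI and EVII. In these cases $|\Pi|\le4$, as we see below, so $\rho$ is a character $\chi$. If $|\Pi|=2$, then $\Pi'=\Pi$ by Lemma 2.1.

Let $R$ be the identity component of the algebraic centralizer of $(e,h,f)$ in the adjoint group. Since $e$ is distinguished, $\operatorname{Lie}R\subset\mathfrak h$. Let $T\subset R$ be a maximal torus defined over $\mathbb R$. Every $r\in\hat H$ that fixes the triple satisfies
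$$|\det(r|\mathfrak p^f)|\; rD=\chi(r)D.\tag{1}$$

### 4.1. The distinguished orbits

These orbits are classified in [Dj, PT]. There are 8 for EIII, 11 for EVII and 17 for EVI. We label them by Bala–Carter type [CM] and give $h$ in the following coordinates.

- **EIII:** $\mathfrak h_{\mathbb C}=\mathfrak{so}_{10}\oplus\mathbb C$ and $h=(a;b)$. The roots are $\pm a_i\pm a_j$. The weights of $\mathfrak p$ are $\pm(\frac12\sum\pm a_i+b)$.
- **EVI:** $\mathfrak h_{\mathbb C}=\mathfrak{so}_{12}\oplus\mathfrak{sl}_2$ and $h=(a;b)$. The roots are $\pm a_i\pm a_j$ and $\pm2b$. The weights of $\mathfrak p$ are $\frac12\sum\pm a_i\pm b$.
- **EVII:** $\mathfrak h_{\mathbb C}=\mathfrak e_6\oplus\mathbb C$ and $h=(a;c;b)$ with $\sum_1^6a_i=0$. The roots are $a_i-a_j$, $\pm2c$ and $a_i+a_j+a_k\pm c$. The weights of $\mathfrak p$ are $\pm(b+a_i\pm c)$ and $\pm(b-a_i-a_j)$.

Each spin sum has an even number of minus signs. The degree $1+m/2$ occurs $\dim\mathfrak p(m)-\dim\mathfrak h(m+2)$ times, where $(m)$ denotes the $m$-eigenspace of $h$. This gives the table below. Exponents denote repetition. For EIII and EVII, a row with $b\neq0$ stands for two orbits, exchanged by an automorphism.

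| Pair | Type | $h$ | Degrees $d_i$ | $\Lambda$ |
|---|---|---|---|---|
| EIII | $2A_1$ | $(1,0^4;\frac32)$ | $(\frac32)^8,2^8$ | $-12$ |
| | $A_2+A_1$ | $(\frac52,\frac32,(\frac12)^3;-\frac34)$ | $(\frac32)^4,2^2,(\frac52)^3$ | $-\frac32$ |
| | $A_3$ | $(2^4,1;\frac32)$ | $2,(\frac52)^4,4$ | $0$ |
| | $2A_2$ | $(4,0^4;0)$ | $2^8$ | $0$ |
| | $A_4$ | $(4^2,2^2,0;0)$ | $2,4$ | $10$ |
| EVII | $(3A_1)''$ | $(0^6;0;2)$ | $2^{27}$ | $-27$ |
| | $A_2+A_1$ | $((\frac23)^2,(-\frac13)^4;2;-\frac23)$ | $(\frac32)^8,2^4,(\frac52)^4$ | $-3$ |
| | $(A_3+A_1)''$ | $(2,0^4,-2;2;2)$ | $2^2,3^8,4$ | $-5$ |
| | $(A_3+A_1)''$ | $(\frac{10}3,(-\frac23)^5;2;\frac23)$ | $2^{10},4$ | $3$ |
| | $A_4$ | $(2,0^4,-2;4;0)$ | $2,3^2,4$ | $15$ |
| | $A_5''$ | $(4,0^4,-4;4;2)$ | $2,4,6$ | $15$ |
| EVI | $A_2$ | $(0^6;2)$ | $2^{31}$ | $-30$ |
| | $2A_2$ | $(4,0^5;0)$ | $2^{22}$ | $-12$ |
| | $D_4(a_1)$ | $(2^6;0)$ | $2^{15},4^2$ | $-6$ |
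| | $D_4(a_1)$ | $(2^4,0^2;2)$ | $2^7,3^8,4^2$ | $-14$ |
| | $D_4$ | $(2^6;4)$ | $2,4^{14},6$ | $-32$ |
| | $A_3+A_2$ | $(4,2^2,1^2,0;1)$ | $(\frac32)^2,2^4,(\frac52)^4,3^2,(\frac72)^2,4$ | $-6$ |
| | $A_4$ | $(4^2,0^4;2)$ | $2^7,4^7$ | $-10$ |
| | $A_4+A_1$ | $\frac12(9,7,5,3,1^2;1)$ | $(\frac32)^2,2^2,(\frac52)^2,3^2,(\frac72)^2,4,\frac92$ | $-\frac32$ |
| | $D_5(a_1)$ | $(5,3^2,2^2,1;2)$ | $(\frac32)^2,2^2,(\frac72)^2,4^2,(\frac92)^2,6$ | $-5$ |
| | $E_6(a_1)$ | $(8^2,4^2,0^2;2)$ | $2,4,6^2,8$ | $6$ |

The other seven EVI orbits have types $A_4+A_2$, $A_6$, $E_6$, $E_6(a_3)$ (twice) and $D_5$ (twice). We will not need their degrees. Lemma 2.4 excludes every row with $\Lambda<0$.

We use Adams's theorem [Ad]. A connected real reductive group has an involution $\mathsf c$, defined over $\mathbb R$, that inverts a given $\tau$-stable fundamental Cartan subgroup and commutes with $\tau$. It sends every real semisimple element to a real conjugate of its inverse. Moreover $\pi\circ\mathsf c\cong\pi^\vee$ for every irreducible $\pi$.

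**Lemma 4.1.** *If $e$ has type $2A_2$, $A_4$ or $E_6(a_1)$, there is $w\in\hat H\cap\mathsf c\operatorname{Aut}(\mathfrak g)^\circ$ that fixes the triple and inverts $T$.*

*Proof.* Apply Adams's theorem in $\mathbf G_{sc}$ to $\exp X$, for small generic $X\in\operatorname{Lie}T$. We get $w\in\mathsf c\operatorname{Aut}(\mathfrak g)^\circ$ inverting $T$. It normalizes the Levi subgroup $L=Z(T)$, in which $e$ is regular, or subregular in $E_6$. So the triple and its image are conjugate under $L(\mathbb C)$.

The centralizer of the triple in the simply connected cover of $L_{der}$ is the centre, which has odd order. Its first real Galois cohomology is trivial, so the two triples are conjugate over $\mathbb R$. We may thus arrange that $w$ fixes the triple.

Finally, $\theta$ is inner and centralizes $T$. So $\theta=\exp(\pi i\operatorname{ad}h/2)\,r$, where $r\in L$ fixes the triple. Hence $r\in Z(L)=T$. These orbits are even, so $r^2=1$. Therefore $w$ commutes with $\theta$. ∎

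### 4.2. EIII

For type $A_3$, the polynomial $D$ is constant. Use the decomposition $\mathfrak e_6=\mathfrak{so}_{10}\oplus\mathbb C\oplus\mathbf{16}\oplus\mathbf{16}^*$ with $e$ regular in $\mathfrak{so}_5\subset\mathfrak{so}_{10}$. Then $\operatorname{Lie}R_{\mathbb C}=\mathfrak{so}_5\oplus\mathbb C$. Its centre acts by one nonzero weight on the four variables of degree $\frac52$, and trivially on the other two. So it has nonzero trace on $\mathfrak p^f$, contradicting (1).

For $2A_2$ and $A_4$, the element $w$ of Lemma 4.1 is outer, so $\chi(w)=-1$. For $2A_2$, the polynomial $D$ is constant, contradicting (1). For $A_4$, the basic invariants of degrees $2$ and $4$ are coordinates on $S$. Since $\Pi=\Pi'$, the element $w$ acts trivially on $S$. This again contradicts (1).

### 4.3. EVII

Write $\mathfrak p_{\mathbb C}=\mathfrak p^+\oplus\mathfrak p^-$, with cubic norms $N^\pm$. The basic invariants are $F_2,F_4,N^+N^-$.

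Let $H_1\subset\hat H$ be the subgroup, of index at most two, that preserves $\mathfrak p^\pm$. It consists of the real points of a form of $(E_6\times\mathbb G_m)/\mu_3$. So $H_1=\{1,\theta\}H_1^\circ$ if its centre is split, and $H_1$ is connected if its centre is compact.

For type $A_4$ we have, under $\mathfrak{sl}_5\oplus\mathfrak{sl}_3\oplus\mathbb C$,
$$\mathfrak e_7=\mathfrak{sl}_5\oplus\mathfrak{sl}_3\oplus\mathbb C\oplus(\mathbf{10}\otimes\mathbf3)_{\pm1}\oplus(\mathbf5\otimes\mathbf3)_{\pm2}\oplus\mathbf5_{\pm3},$$
where duals are suppressed. The two variables of degree $3$ come from $\mathbf5_{\pm3}$. So $T$ acts on them by opposite nonzero weights, and it fixes the other two variables.

*Split centre.* Suppose $\chi(\theta)=-1$. Then $\operatorname{sgn}N^+$ is $(H_1,\chi)$-equivariant. Its translates by elements outside $H_1$ depend only on the $\mathfrak p^-$ component. So its $\chi$-average over $\hat H/H_1$ is nonzero on an open set, contrary to Lemma 2.2.

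Hence $\xi$ is even. The form $q$ is split, so $l$ is even by Lemma 2.3. In the three remaining rows $\Lambda$ is odd and $\deg D$ is even; for $A_4$ this follows from $T$-invariance. This contradicts $\deg D=\Lambda-l$.

*Compact centre.* Here $|\Pi|\le2$. The element $h$ has real eigenvalues, so its central component $b$ is zero. Thus $e$ has type $A_4$.

By transversality, $N^+$ and its complex conjugate $N^-$ restrict to nonzero $T$-eigenfunctions of degree $3$ on $S$. The basic invariants remain algebraically independent on $S$. So $(F_2,F_4,N^+)$ identifies $S$ with $\mathbb R^2\times\mathbb C$, and $T(\mathbb R)$ acts by the rotations of $\mathbb C$.

The element $w$ inverts $T$, so it exchanges the lines spanned by $N^+$ and $N^-$. Hence $\chi(w)=-1$. It fixes the invariants, so it acts as a reflection of $\mathbb C$. But a rotation-invariant distribution is reflection-invariant. This contradicts (1).

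### 4.4. EVI

Here $\mathbf G_{ad}^\theta$ is connected, so $\Pi$ embeds in $\pi_0(\operatorname{Aut}\mathfrak g)$. Thus $\mathfrak g$ is $E_{7(7)}$ or $E_{7(-25)}$, and $\chi(r)=-1$ exactly when $r$ does not lift to $\mathbf G_{sc}(\mathbb R)$. For these forms the representation $\mathbf{56}$ is real. Also $\mathsf c\notin\operatorname{Aut}(\mathfrak g)^\circ$, because $-1$ is not in the Weyl group of the maximal compact subalgebra $\mathfrak{su}_8$ or $\mathfrak e_6\oplus\mathbb R$.

*Types $A_4+A_2$, $A_6$, $E_6$, $E_6(a_3)$, $D_5$.* In Bourbaki numbering, $T$ contains the fundamental coweight $\omega_i^\vee$ with $i=5,2,7,7,7$ respectively. Its weights on $\mathbf{56}$ lie in $\frac12+\mathbb Z$. We claim that $R$ is split.

In the first four cases $R$ has type $A_1$. By the half-integrality, all its constituents in $\mathbf{56}$ have even dimension. The largest constituent has multiplicity equal to the dimension of the top $\omega_i^\vee$-weight space, which is $3,7,1,1$ respectively. These numbers are odd, so that constituent is real. This is impossible for $SU(2)$.

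For $D_5$, the group $R$ has type $A_1\times A_1$. Under $\mathfrak{sl}_2\oplus\operatorname{Lie}R$,
$$\mathbf{56}=(\mathbf{11}+\mathbf5)\otimes(\mathbf2,\mathbf1)\ \oplus\ \mathbf9\otimes(\mathbf1,\mathbf2)\ \oplus\ \mathbf1\otimes(\mathbf3,\mathbf2).$$
Both two-dimensional representations are multiplicity spaces, so they are real. This proves the claim.

Choose $T$ split and put $r=\omega_i^\vee(-1)$. Its lifts act by $\pm\sqrt{-1}$ on the real weight spaces of $\mathbf{56}$, so $\chi(r)=-1$. On the other hand, $D$ is killed by the semisimple algebra $\operatorname{Lie}R$. So it is fixed by the connected group $R(\mathbb C)$, which contains $r$. This contradicts (1).

*Type $E_6(a_1)$.* Here $\theta=\exp(\pi i\operatorname{ad}h/2)$, and $\mathbf{27}=\mathbf{13}+\mathbf9+\mathbf5$ under the triple. So $\mathfrak p^e$ lies in the Levi factor $\mathfrak e_6$.

By the Brieskorn–Slodowy theorem [Sl], the complex Slodowy slice in $\mathfrak e_6$ has as coordinates the invariants $F_2,F_5,F_6,F_8,F_9$ and functions $X,Y,Z$ of degrees $3,4,6$. Modulo these five invariants,
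$$F_{12}\equiv X^4+Y^3+Z^2 .$$
The cotangent space of the slice at $e$ is $\mathfrak e_6^{\,e}$, and its Lie bracket is the linearized Poisson bracket. On the Kleinian surface, the Poisson bracket is homogeneous and nondegenerate away from the origin. So it is a nonzero constant multiple of the Jacobian bracket. Hence
$$[dX,dY]=c\,dZ+c'\,dF_6,\qquad c\ne0.\tag{2}$$
We have $dX\in\mathfrak h^e_{\mathbb C}$, and $\mathfrak p^e_{\mathbb C}$ has basis $dF_2,dY,dF_6,dZ,dF_8$.

The element $w$ of Lemma 4.1 has $\chi(w)=-1$. Its square is inner on $\mathfrak e_6$ and fixes the triple, so it is trivial there. Like every automorphism of $\mathfrak e_6$, the element $w$ fixes the invariants of even degree. So it fixes $dF_2,dF_6,dF_8$, and the term $Y^3$ forces it to fix $dY$.

Now $D$ is $w$-odd and has weighted degree at most $6$. So $D$ is a linear form that vanishes on all the basis vectors except possibly $dZ$. It is also the transversal symbol of $\xi$, so the nilradical of $\mathfrak h^e$ kills it. By (2), it vanishes on $dZ$. Thus $D=0$, a contradiction.

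This completes the proof of Theorem D. ∎

## 5. Proofs of Theorems B and A

### Proof of Theorem B

Let $g$ be admissible, and let $\tilde H$ be generated by $\operatorname{Ad}H$ and $\operatorname{Ad}g$. If the assertion fails, some nonzero distribution transforms by a character $\chi$ of $\tilde H$ with $\chi|_H=1$ and $\chi(g)=-1$.

Write $\mathfrak p=\mathfrak z\oplus\mathfrak p'$, with $\mathfrak z$ central and $\mathfrak p'\subset[\mathfrak g,\mathfrak g]$. The group $\tilde H$ acts on $\mathfrak z$ through a finite quotient. Let $N$ be the kernel. Pair with a test function on $\mathfrak z$ and apply Theorem D to the image of $N$. We find a semisimple $v\in\mathfrak p'$ such that $\chi$ is trivial on $N_v$.

For generic $z\in\mathfrak z$ we have $\tilde H_{z+v}=N_v$. Since $g$ preserves the closed orbit of $z+v$, this stabilizer contains an element with $\chi=-1$. This is a contradiction. ∎

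### Proof of Theorem A

We first extend to real pairs a device used over $\mathbb C$ in [Ge], where it is credited to Li, Xiao and Yu.

**Lemma 5.1.** *If $F=\mathbb R$ and $\mathbf G$ is connected, then $m(\pi)=m(\pi^\vee)$ for every irreducible $\pi$.*

*Proof.* It suffices to show that $\mathsf c\theta\mathsf c^{-1}$ is $G$-conjugate to $\theta$. Choose a $\theta$-stable maximal torus of $G^\tau$, and let $\mathsf c$ invert its centralizer $\mathbf T$.

Then $\mathsf c\theta\mathsf c^{-1}=\operatorname{Ad}(t)\theta$, where $t\in T_c:=\mathbf T_{ad}(\mathbb R)^\tau$ and $t\theta(t)=1$. Since $\tau$ permutes a set of simple roots, $T_c$ is a compact torus. Its character group is the lattice $Q$ spanned by the restricted roots. It suffices to write $t=u\theta(u)^{-1}$ with $u\in T_c$. Equivalently, we must show that $Q^\theta$ kills $t$.

Let $Q_0$ be spanned by the $\theta$-fixed restricted roots. Choose a positive system in which $-\theta$ preserves the set of all other positive roots. Then $-\theta$ permutes a basis of $Q/Q_0$. It follows that $Q^\theta=(1+\theta)Q+Q_0$.

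The first summand kills $t$. Let $\alpha$ be a $\theta$-fixed restricted root. The eigenspaces of $\tau$ in $\mathfrak g_\alpha$ have dimension at most one. By duality, $\theta$ acts by the same sign on corresponding eigenspaces in $\mathfrak g_\alpha$ and $\mathfrak g_{-\alpha}$. These are exchanged by $\mathsf c$. Hence $\alpha(t)=1$. ∎

Let $Y\in\mathfrak p$ be regular semisimple, with Cartan subspace $\mathfrak b$. Then $Z_G(Y)=Z_G(\mathfrak b)$. So the conditions $\operatorname{Ad}(g)Y\in\mathfrak p$, $\operatorname{Ad}(g)\mathfrak b\subset\mathfrak p$ and $g^{-1}\theta(g)\in Z_G(\mathfrak b)$ are equivalent. Condition (3) therefore says that for every Cartan subspace $\mathfrak b$,
$$g^{-1}\theta(g)\in Z_G(\mathfrak b)\ \Longrightarrow\ g\in HZ_G(\mathfrak b).\tag{3$'$}$$

**(3)⇒(4).** Compare [Ca, §4]. If $HgH$ is closed, then $x=g^{-1}\theta(g)$ is semisimple [AG1, Proposition 7.2.1]. Choose a real Cartan subspace $\mathfrak b$ of $\mathfrak p_x$. By [Ri], it is a Cartan subspace of $\mathfrak p$, and $x\in\exp\mathfrak b_{\mathbb C}$. By (3′) we may assume $g\in Z_G(\mathfrak b)$. Then $g$ commutes with $x$, and hence with $\theta(g)$. So $g\theta(g)\in H$, and $\sigma(g)\in Hg$.

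**(4)⇒(5).** A good pair all of whose descendants are regular is GK [AG1, Theorem 7.4.5]. Apply Theorem B.

**(5)⇒(1).** The Gelfand–Kazhdan criterion gives $m(\pi)m(\pi^\vee)\le1$ [AG1, Theorem 8.1.5]. Apply Lemma 5.1.

**(1)⇒(2)** is immediate.

**(2)⇒(3).** Suppose $\operatorname{Ad}(g)\mathfrak b\subset\mathfrak p$. After conjugating by $H$, we may assume that $\mathfrak b=\mathfrak t\oplus\mathfrak a$ is $\tau$-stable, with $\mathfrak t$ elliptic and $\mathfrak a$ hyperbolic. Write $Z_G(\mathfrak a)=M\times\exp\mathfrak a$ with $M$ stable under $\theta$ and $\tau$, and put $H_M=M\cap H$. Let $P$ be the parabolic defined by a generic $X\in\mathfrak a$, with nilradical $\mathfrak n$.

Let $\omega$ be an irreducible unitary representation of $M$. For generic $\nu\in i\mathfrak a^*$, the unitary representation $\operatorname{Ind}_P^G(\omega\otimes e^\nu)$ is irreducible. By [CD], its multiplicity is at least
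$$\sum_{HxP\text{ open}}\dim\operatorname{Hom}_{M\cap x^{-1}Hx}(\omega^\infty,\mathbb C),$$
where the representatives satisfy $\operatorname{Ad}(x)\mathfrak a\subset\mathfrak p$. So (2) implies that there is only one open double coset, and that $(M,H_M)$ satisfies (2).

Both $HP$ and $HgP$ are open, so we may assume $g\in P$. Then $\operatorname{Ad}(g)X\in(X+\mathfrak n)\cap\mathfrak p=\{X\}$, so we may assume $g\in M$.

Put $K=M^\tau$ and $Z=Z_M(\mathfrak t)$. Elliptic Cartan subspaces are conjugate under $H_M^\circ$, so we may further assume $g\in N_K(\mathfrak t)$. The Weyl group of $\mathfrak t$ in the connected compact group $K^\circ$ is realized in $(K\cap H)^\circ$. It follows that
$$N_M(\mathfrak t)\cap H_MM^\circ Z\subset H_MZ,\qquad H_M\cap M^\circ Z=H_M^\circ(Z\cap K\cap H).\tag{4}$$
So it suffices to show that $g\in H_MM^\circ Z$.

Take a sufficiently regular algebraic character $\lambda=\lambda_0-\theta\lambda_0$ of $Z_{\mathbf G}(\mathfrak b)$. Both $\lambda$ and $g\lambda$ are trivial on $Z\cap H$. Let $\omega_0$ be the representation of $M^\circ Z$ cohomologically induced from a unitary character of $Z$, using the parabolic subalgebra defined by $\lambda|_{\mathfrak t}$. Normalize it so that the highest vector $v$ of its lowest $K^\circ$-type transforms by $\lambda$ under $Z\cap K$. Then $\omega=\operatorname{Ind}_{M^\circ Z}^M\omega_0$ is unitary. It is irreducible, since its $M^\circ$-summands have different lowest $K^\circ$-types.

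By [FJ, Sc, Vo], $\omega_0|_{M^\circ}$ is a Flensted-Jensen discrete series of $M^\circ/H_M^\circ$. It therefore has a continuous $H_M^\circ$-invariant functional that is nonzero on the lowest $K^\circ$-type. By the Cartan–Helgason theorem, this functional is nonzero on $v$.

Extend it by zero to $\omega$ and average over $H_M/H_M^\circ$. By (4), the average is still nonzero on $v$. It is supported on the summands indexed by $H_MM^\circ Z$. The same construction with $g\lambda$ and $gv$ gives a nonzero invariant functional supported on the summands indexed by $H_MgM^\circ Z$. Multiplicity one forces these two sets to coincide. This proves (3′). ∎

**Remark.** Carmeli [Ca] conjectured that a real pair is good whenever $H$ has a unique open orbit on every flag manifold. For reductive groups this condition cannot replace (3). Take
$$\mathbf G=(SL_2^2\times\mathbb G_m^2)/\mu_2,\qquad\theta(g_1,g_2,a,b)=(g_2,g_1,a,b^{-1}),$$
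with $\mu_2$ embedded diagonally. Then $H$ acts through the diagonal $SL_2(\mathbb R)$, which has one open orbit on $\mathbb P^1\times\mathbb P^1$. Let $d=\operatorname{diag}(i,-i)$ and $0\ne Y\in\mathfrak{so}_2$. The real point $(d,d,i,i)$ conjugates $(Y,-Y)$ to $(-Y,Y)$, and no element of $H$ does.

## 6. Proof of Theorem C

Let $E/F$ be a quadratic extension of $p$-adic fields, with quadratic character $\eta$. Choose $c\in F^\times$ with $\eta(c)=-1$. Let $V$ be the space of Hermitian $2\times2$ matrices. Give $W=V\oplus Fw$ the form $q(v+tw)=\det v+ct^2$.

Let $\mathbf G=\mathrm{Spin}(W)$, and let $\theta$ be conjugation by $w$ in the Clifford algebra. Then $H=SL_2(E)$ acts on $\mathfrak p=Vw\cong V$ by $v\mapsto bvb^*$.

Each level set $\det v=d\ne0$ is a single $H$-orbit. Indeed, Hermitian forms are classified by their discriminant, and the determinant of a unitary group takes every value of norm one. The matrices $azz^*$ of rank one form two orbits, distinguished by $\eta(v):=\eta(a)$.

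**The pair is not regular.** Put $u=\operatorname{diag}(1,c)\in V$ and $g=uw/c\in G$. Then $g^2=-1$ and $\theta(g)=-g$. The element $g$ acts on $W$ as the product of the reflections in $u$ and $w$. It acts on $\mathfrak p$ by
$$v\longmapsto c^{-1}u\,v^{\mathrm{adj}}\,u .$$
This map preserves the determinant, so $g$ is admissible. Invariant distributions on $\{\det\ne0\}$ are pulled back by $\det$, so $g$ fixes them.

However, $g$ exchanges the two orbits of rank one, because $\eta(c)=-1$. Let $\mu$ be the push-forward of Haar measure under the proper map $E^2\to V$, $z\mapsto zz^*$. Then $\mu$ is $H$-invariant and is not $g$-invariant.

**The pair is good but not GK.** A double coset $HxH$ corresponds to the $H$-orbit of $x\cdot w=v+tw$, where $\det v=c(1-t^2)$. A closed double coset is therefore determined by $t$. Since $\sigma$ preserves $t$, the pair is good.

For isotropic $v$ we have $\exp(vw)\cdot w=w+2cv$. Also $\sigma(g\exp X)=g\exp(\operatorname{Ad}(g)^{-1}X)$ for nilpotent $X\in\mathfrak p$. Push $\mu$ forward by $v\mapsto g\exp(vw)H$. The result defines a bi-$H$-invariant distribution on $G$ whose support is not $\sigma$-stable.

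**The pair is not Gelfand.** Let $I$ be the principal series of locally constant functions on the punctured cone $\{q=0\}\setminus\{0\}$ that are homogeneous of character $\eta|\cdot|^{-2}$. On this cone $t$ is a submersion. The generalized functions
$$\eta(v)\delta(t)\qquad\text{and}\qquad\mathrm{p.v.}\ \eta(t)|t|^{-1}$$
are $H$-invariant and homogeneous of character $\eta|\cdot|^{-1}$. So they define $H$-invariant functionals $\ell_1,\ell_2$ on $I$. These are eigenvectors of $g$, with the distinct eigenvalues $\eta(-c)$ and $\eta(-1)$.

The points of the cone with $v_{11}=1$ are parametrized by $(v_{12},t)\in E\times F$. This chart misses exactly one isotropic line, and its translations are induced by elements of $G$. For $\varphi\in I$ put $\Phi_\varphi(t)=\int_E\varphi(z,t)\,dz$. Since $\varphi(z,t)=O(\|(z,t)\|^{-4})$, the function $\Phi_\varphi$ is bounded and integrable. Up to normalization,
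$$\ell_1(\varphi)=\Phi_\varphi(0),\qquad\ell_2(\varphi)=\mathrm{p.v.}\int_F\Phi_\varphi(t)\,\eta(t)|t|^{-1}dt.$$
In the second formula, the two sides could differ only by a multiple of evaluation on the missing line. Both sides are invariant under the split torus of $H$, and that evaluation is not. So they agree.

Let $I'$ be the largest subrepresentation killed by $\ell_1$. By translation, $\Phi_\varphi=0$ for $\varphi\in I'$. So $\ell_2$ also kills $I'$. Let $\pi$ be an irreducible subrepresentation of $I/I'$. Then $\ell_1|_\pi\ne0$.

Convolution with $\mathrm{p.v.}\,\eta(t)|t|^{-1}$ is injective on $L^2(F)$, since its Fourier multiplier is a nonzero multiple of $\eta$. If $\ell_2$ vanished on $\pi$, translation would therefore give $\Phi_\varphi=0$ for all $\varphi\in\pi$, and so $\ell_1|_\pi=0$. Thus both functionals are nonzero on $\pi$. Their $g$-eigenvalues differ, so $m(\pi)\ge2$. ∎
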